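\documentclass{amsart}
\usepackage{amssymb, amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Bor}{Bor}
\DeclareMathOperator{\Clop}{Clop}
\newcommand{\om}{\omega}
\newcommand{\al}{\aleph}
\newcommand{\Cs}{{}^{\om}2}
\newcommand{\cont}{\mathfrak{c}}
\newcommand{\res}{\upharpoonright}
\newcommand{\Sg}[1]{\boldsymbol{\Sigma}^0_{#1}}
\newcommand{\Pg}[1]{\boldsymbol{\Pi}^0_{#1}}
\newcommand{\ap}{\leq_{\mathrm{ap}}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcI}{\mathcal{I}}
\newcommand{\mcX}{\mathcal{X}}

\title[Borel liftings beyond the Freese-Nation property]{Borel liftings beyond the Freese-Nation property: Stone's problem and Martin's Axiom}
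\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 28A51, 03E15; Secondary: 03E35, 03E50, 06E05}
\keywords{Borel lifting, linear lifting, Borel hierarchy, Martin's Axiom, Open Coloring Axiom, weak Freese-Nation property, boolean algebra}

\begin{document}

\begin{abstract}
We prove in ZFC that no lifting of Lebesgue measure takes its values in a bounded level of the Borel hierarchy, answering a question of A.~H.~Stone. The same is true of linear liftings and of the category algebra.

We deduce that Martin's Axiom for $\al_1$ dense sets implies that there are no Borel liftings at all. Thus, under Martin's Axiom, a Borel lifting exists iff the Continuum Hypothesis holds. The axiom is needed only for $\sigma$-$n$-linked posets, for any one $n\geq 2$, and the Open Coloring Axiom has the same consequence.

In contrast, Borel liftings are consistent with $\cont=\al_2$ and Martin's Axiom for $\sigma$-centered posets. In particular, they can exist when $\mathcal{P}(\om)$ lacks the weak Freese-Nation property.
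\end{abstract}

\maketitle

\section{Introduction}

Von Neumann and M.~H.~Stone~\cite{vns} studied when representatives can be chosen from the classes of a quotient boolean algebra so as to respect the boolean operations. The best known case of their problem concerns Borel sets.

\begin{definition}\label{dlift}
Let $Y$ be a Polish space and let $\mcI$ be a proper $\sigma$-ideal of $\Bor(Y)$ containing all singletons. A \emph{Borel linear lifting} for $\mcI$ assigns to each $S\in\Bor(Y)$ a Borel function $\rho(S)\colon Y\rightarrow[0,1]$ such that
\begin{itemize}
\item $\rho$ is finitely additive and $\rho(Y)=1$,
\item $\rho(S)=0$ for all $S\in\mcI$, and
\item $\rho(S)$ agrees with the indicator $1_S$ outside a member of $\mcI$.
\end{itemize}
If each $\rho(S)$ is the indicator of a set, then we identify it with that set and call $\rho$ a \emph{Borel lifting}.
\end{definition}

A Borel lifting is thus a homomorphic right inverse of the quotient map onto $\Bor(Y)/\mcI$. We speak of liftings for \emph{measure} and for \emph{category} when $\mcI$ is the null or the meager ideal of $[0,1]$ or $\Cs$. A positive linear lifting of $L^\infty$ with Borel values, restricted to indicators, is a Borel linear lifting in the above sense.

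Under CH, Borel liftings exist~\cite{vns}. Shelah~\cite{sh} used an oracle-cc iteration to produce a model with no Borel lifting for measure, and Burke and Shelah~\cite{bs} did the same for linear liftings. Carlson, Frankiewicz, and Zbierski~\cite{cfz} showed that a Borel lifting for measure exists after $\al_2$ Cohen reals are added to a model of CH. The positive results are explained by an interpolation property of Fuchino, Koppelberg, and Shelah~\cite{fks}, which we state in Milovich's two-parameter form.

\begin{definition}[\cite{fks}; \cite{mil}]
A boolean algebra $A$ has the $(\lambda,\kappa)$-FN if each $a\in A$ can be given sets $f(a)\in[A]^{<\lambda}$ and $g(a)\in[A]^{<\kappa}$ such that both $f(a)\cap g(b)$ and $g(a)\cap f(b)$ meet the interval $[a,b]$ whenever $a\leq b$. For a subalgebra $B$, write $B\leq_\kappa A$ if every principal ideal of $A$ meets $B$ in an ideal with fewer than $\kappa$ generators.
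\end{definition}

For regular $\lambda>\kappa$, the $(\lambda,\kappa)$-FN holds iff $B\leq_\kappa A$ for a club of subalgebras $B$ of size less than $\lambda$ (\cite{mil}, Theorem~3.3). The $(\al_2,\al_1)$-FN is the weak Freese-Nation property, or WFN. A partial lifting defined on $B\leq_{\al_1}A$ puts only countably many constraints on the next element, and so it can be extended by one step. This is the idea behind the theorem that a Borel lifting for measure exists whenever $\cont\leq\al_2$ and $\mathcal{P}(\om)$ has the WFN. (See Koppelberg~\cite{ko}, Geschke~\cite{ge}, and \S535 of Fremlin~\cite{fr}.)

Two questions are left by this method. First, each step takes countable unions of sets chosen earlier, so the construction gives no bound on Borel rank. A.~H.~Stone asked whether some lifting for measure can have bounded rank (see the problems in \S535 of~\cite{fr}). Second, $\mathcal{P}(\om)$ lacks the WFN if $\mathfrak{b}>\al_1$~\cite{fks}, so the method says nothing about Martin's Axiom with $\cont=\al_2$, or about the Proper Forcing Axiom. We know of no published result deciding whether Borel liftings exist under these axioms.

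In this paper, we answer both questions, using the first answer to obtain the second. In Section~\ref{forest}, we prove an embedding lemma for the canonical complete sets of the Borel hierarchy. In Section~\ref{climb}, we show in ZFC that every Borel linear lifting has values of arbitrarily high Baire class (Theorem~\ref{stone}). In Section~\ref{axioms}, we show that there is no Borel linear lifting for measure or for category if $\mathrm{MA}_{\al_1}$ holds for $\sigma$-$n$-linked posets for some $n\geq2$ (Theorem~\ref{ma}), or if the Open Coloring Axiom holds (Theorem~\ref{oca}). In Section~\ref{without}, we show that ``$\sigma$-$n$-linked'' cannot be replaced by ``$\sigma$-centered,'' and hence that the WFN is not necessary for a Borel lifting (Theorem~\ref{centered}).

We use Borel determinacy and standard facts about Polish spaces, all of which are in~\cite{ke}. By convention, $\Pg{0}$ means clopen.

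\section{Switching labels in a well-founded forest}\label{forest}

Fix an integer $k\geq1$ and a countable ordinal $\xi\geq1$. Let $T$ be a countable ranked forest consisting of $k$ trees with roots of rank $\xi$, together with infinitely many isolated nodes of rank $0$. The nodes of rank $0$ are the leaves. Every other node $v$ has children $v_0,v_1,\ldots$ of smaller rank, and we require that
\begin{equation}\label{fewlow}
\text{for each $\gamma<\rk v$, only finitely many $v_n$ have rank less than $\gamma$.}
\end{equation}

\begin{definition}
Let $X$ be the Cantor space of all maps from the leaves of $T$ to $2$. A leaf $v$ is \emph{on} at $x\in X$ if $x(v)=1$. Any other node is on at $x$ iff none of its children is. A node that is not on is \emph{off}, and we also call these two states the \emph{labels} $1$ and $0$. Let $L_v$ be the set of points at which $v$ is on.

For $\beta\geq1$, let $\tau_\beta$ be the topology generated by the sets $L_v$ and $X\setminus L_v$ with $\rk v<\beta$. Let $\tau$ be the topology generated by all these sets.
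\end{definition}

Thus, $\tau_1$ is the usual topology and $L_v\in\Pg{\rk v}$. The topology $\tau$ is Polish because the labelings that obey the above rule form a $G_\delta$ subset of ${}^T2$. A \emph{basic} set is a nonempty set defined by prescribing finitely many labels. In this section and the next, ``meager'' and ``comeager'' in $X$ refer to $\tau$, while continuity and Borel classes refer to $\tau_1$.

\begin{lemma}\label{basic}\
\begin{enumerate}
\item\label{univ} If $r^0,\ldots,r^{k-1}$ are the roots of rank $\xi$ and $S_0,\ldots,S_{k-1}$ are $\Pg{\xi}$ subsets of $\Cs$, then some continuous $\chi\colon\Cs\rightarrow X$ satisfies $\chi^{-1}[L_{r^j}]=S_j$ for all $j<k$.
\item\label{realize} Let $p$ be a finite partial map from $T$ to $2$ that never gives the value $1$ to both a node and one of its children. Then $p$ agrees with the labels at some $x\in X$.
\end{enumerate}
\end{lemma}
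\begin{proof}
Disjoint subtrees use disjoint coordinates, so in both parts we argue by induction on rank for the subtree at a node $v$. Leaves are trivial.

\eqref{univ}: The complement of a $\Pg{\rk v}$ set is a countable union of sets from classes $\Pg{\gamma}$ with $\gamma<\rk v$. By \eqref{fewlow}, we can assign these sets to distinct children of sufficient rank. Assign $\varnothing$ to the other children and apply the inductive hypothesis.

\eqref{realize}: If $p(v)=1$, give every child the value $0$. If $p(v)=0$, give the value $1$ to a child whose subtree misses $\dom p$. If $v\notin\dom p$, do nothing. Now apply the inductive hypothesis at each child.
\end{proof}

The next lemma is a form of the rank analysis familiar from Steel's forcing~\cite{st} and Miller's $\alpha$-forcing~\cite{mi}.

\begin{lemma}\label{rank}
For $1\leq\beta<\om_1$, every $\Sg{\beta}$ subset of $X$ differs from a $\tau_\beta$-open set by a meager set.
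\end{lemma}
\begin{proof}
The case $\beta=1$ is trivial. If $\beta>1$, then, by induction, a $\Sg{\beta}$ set is, modulo a meager set, a countable union of sets each of which is $\tau_\gamma$-closed for some $1\leq\gamma<\beta$. Such a set $K$ differs from its $\tau$-interior by a meager set. Hence, it suffices to show that this interior is $\tau_{\gamma+1}$-open.

Let $x$ be in the interior. Choose a finite $G\subseteq T$ such that $K$ contains every point with the same labels as $x$ on $G$. Let $G'$ consist of the nodes of $G$ of rank at most $\gamma$, together with all nodes of rank less than $\gamma$ whose parent is in $G$ and has rank greater than $\gamma$. By \eqref{fewlow}, $G'$ is finite. We show that every $y$ with the same labels as $x$ on $G'$ is in $K$.

Let $H$ be a finite set of nodes of rank less than $\gamma$. The labels of $x$ on $G$ and those of $y$ on $H$ agree on $G\cap H$. If one member of a parent-child pair is in $G$ and the other is in $H$, then one of them is in $G'$, so the two labels are both labels of $x$ or both labels of $y$. By Lemma~\ref{basic}, some point agrees with $x$ on $G$ and with $y$ on $H$. Therefore, $y$ is in the $\tau_\gamma$-closure of $K$, which is $K$.
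\end{proof}

\begin{definition}
An \emph{embedding} is a continuous injection $\varphi\colon X\rightarrow X$. It \emph{preserves} $F\subseteq T$ if $x$ and $\varphi(x)$ always have the same labels on $F$. If $v$ is not a leaf and is off at $x$, then $n_v(x)$ denotes the least $n$ such that $v_n$ is on at $x$.
\end{definition}

As in Wadge's lemma, determinacy turns the lower bounds implicit in Lemma~\ref{rank} into continuous maps.

\begin{lemma}\label{switch}
Suppose that $F\subseteq T$ is finite, $C\subseteq X$ is comeager, $v$ is not a leaf, and $N\subseteq\om$ is infinite. Then there is an embedding $\varphi$ that preserves $F$, has range contained in $C$, and is such that $n_v$ takes only finitely many values outside $N$ on the range of $\varphi$.
\end{lemma}
\begin{proof}
We may assume that $v\in F$ and that $C$ is a dense $G_\delta$ set for $\tau$.

First, we reduce to finding a continuous $\varphi$ that need not be injective. Let $J$ be the set of isolated nodes outside $F$ and write $(X,\tau)={}^J2\times X'$. The pairs $(P,y)$ with $P\times\{y\}\subseteq C$ form a dense $G_\delta$ subset of the product of the hyperspace of ${}^J2$ with $X'$. By the Kuratowski-Ulam theorem, $P\times C'\subseteq C$ for some Cantor set $P$ and some dense $G_\delta$ set $C'\subseteq X'$. Given a continuous map that works for ${}^J2\times C'$, we obtain the desired embedding by replacing its first coordinate with a homeomorphism from $X$ onto $P$.

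Let $H$ be the set of nodes $h\notin F$ such that the parent $w$ of $h$ is in $F$ and $\rk h<\rk u<\rk w$ for some $u\in F$. By \eqref{fewlow}, $H$ is finite. Say that $w\in F$ is \emph{canceled} at $z$ if $w$ is not a leaf, $w$ is off at $z$, and all children of $w$ in $F$ are off at $z$. Fix an assignment of labels to the leaves in $F$, and let $X_0$ be the clopen set that it defines. It suffices to define $\varphi$ on each such $X_0$. Let $Z$ be the $\tau$-open set of all $z\in X_0$ such that
\begin{itemize}
\item every node of $H$ is off at $z$, and
\item if $v$ is canceled at $z$, then $n_v(z)\in N$.
\end{itemize}
If $v$ is off but not canceled, then $n_v$ is at most $\max\{n:v_n\in F\}$. Hence, $n_v$ takes only finitely many values outside $N$ on $Z$.

Let players I and II alternately play the coordinates of points $x,z\in X_0$, respectively. Player II wins iff $z\in Z\cap C$ and $x$ and $z$ have the same labels on $F$. A winning strategy for II gives the map we want. The game is Borel, so it suffices to refute the assumption that I has a winning strategy. Such a strategy gives a continuous $g\colon X_0\rightarrow X_0$ such that $z$ and $g(z)$ have different labels somewhere on $F$ for every $z\in Z\cap C$.

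For each $w\in F$ that is not a leaf, the set $\{z\in X_0: w\text{ is off at }g(z)\}$ is $\Sg{\rk w}$. By Lemma~\ref{rank}, after shrinking $C$ we may assume that it agrees on $C$ with a $\tau_{\rk w}$-open set $O_w$. Call $z\in Z$ \emph{good} if $z\in O_w$ for every $w$ canceled at $z$. There is a good point at which nothing is canceled. Indeed, label $H$ with $0$, label the leaves of $F$ as in $X_0$, recursively give each other $w\in F$ the label $1$ iff all its children in $F$ have label $0$, and apply Lemma~\ref{basic}.

List the ranks of the members of $F$ in increasing order, and let the \emph{score} of a good point be the corresponding list of numbers of canceled nodes. Choose a good $z$ with lexicographically greatest score. The good points with a given score form a $\tau$-open set, so we may choose $z\in C$. Let $u\in F$ be a node of least rank whose labels at $z$ and $g(z)$ differ, and set $\beta=\rk u$. Then $\beta>0$. If $u$ were off at $z$ and on at $g(z)$, then its children in $F$ would be off at both points, so $u$ would be canceled at $z$; but then $z\in O_u$, which is absurd. Therefore, $u$ is on at $z$ and $z\in O_u$.

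Choose a finite set $G$ of nodes of rank less than $\beta$ such that every point agreeing with $z$ on $G$ is in $O_u$ and is in $O_w$ for each $w$ of rank at most $\beta$ canceled at $z$. Enlarge $G$ to contain all nodes of $F$ of rank less than $\beta$. If $v$ is canceled at $z$ and $\rk v\leq\beta$, also put $v_0,\ldots,v_{n_v(z)}$ into $G$. Choose $n\in N$ such that the subtree at $u_n$ misses $F\cup G\cup H$. Define a finite labeling $p$ as follows.
\begin{itemize}
\item On $G\cup H\cup\{u_0,\ldots,u_{n-1}\}$, and on the nodes of $F\setminus\{u\}$ of rank $\beta$, copy the labels of $z$.
\item Set $p(u)=0$ and $p(u_n)=1$.
\item For $w\in F$ of rank greater than $\beta$, recursively set $p(w)=1$ iff $p$ vanishes on the children of $w$ in $F$.
\end{itemize}

Let us check that no node $w$ with $p(w)=1$ has a child $h$ with $p(h)=1$. If $\rk w>\beta$, then $w\in F$ and $h\notin F$; since $p$ vanishes on $H$, we get $\rk h<\beta$, which puts $h$ in $H$ after all. If $w=u_n$, then no child of $w$ is in $\dom p$. In the remaining case, both labels were copied from $z$. Hence, by Lemma~\ref{basic}, some $z'\in X_0$ realizes $p$.

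The nodes canceled at $z'$ are exactly $u$ and the nodes of rank at most $\beta$ canceled at $z$. Moreover, $n_u(z')=n\in N$. By the choice of $G$, the point $z'$ is in $Z$ and is good. Its score is greater than that of $z$, a contradiction.
\end{proof}

\section{Climbing the Borel hierarchy}\label{climb}

Recall that a boolean algebra $A$ has the \emph{countable separation property} if, whenever $P,Q\subseteq A$ are countable and $p\wedge q=0$ for all $p\in P$ and $q\in Q$, some element of $A$ is above every member of $P$ and disjoint from every member of $Q$. Every $\sigma$-complete algebra has this property. Fix an algebra $A$ that has it.

\begin{definition}
A \emph{Borel family} over a Cantor space $K$ is a family $\mu=(\mu_x:x\in K)$ of finitely additive probability measures on $A$ such that $x\mapsto\mu_x(e)$ is Borel for each $e\in A$. It \emph{represents} $S\subseteq K$ if some $e\in A$ satisfies $\mu_x(e)=1_S(x)$ for all $x\in K$. It is \emph{faithful} if it represents every clopen set. Given a continuous map $\varphi$ into $K$, we write $\varphi^*\mu$ for the family $(\mu_{\varphi(x)})_x$.
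\end{definition}

The represented sets are closed under finite unions and complements. If $\mu$ is faithful and $\varphi$ is a continuous injection from a Cantor space, then $\varphi^*\mu$ is faithful.

Call a node $v\in T$ \emph{reachable} if, for every faithful $\mu$ over $X$ and every finite $F\subseteq T$, there is an embedding $\varphi$ preserving $F$ such that $\varphi^*\mu$ represents $L_v$. Leaves are trivially reachable. We will show that all nodes are. The first step is a fusion argument that handles all children of a node at once, though only on a comeager set.

\begin{lemma}\label{fusion}
Suppose that $v$ is not a leaf, every $v_n$ is reachable, $\mu$ is faithful over $X$, and $F\subseteq T$ is finite. Then there are an embedding $\psi$, elements $e_n\in A$, and a comeager $C\subseteq X$ such that, for all $x\in C$, the points $x$ and $\psi(x)$ have the same labels on $F$ and
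\[
\mu_{\psi(x)}(e_n)=1_{L_{v_n}}(x)\quad\text{for all }n<\om.
\]
\end{lemma}
\begin{proof}
We construct finite sets $F=F_0\subseteq F_1\subseteq\cdots$ and embeddings $\varphi_j$ preserving $F_{j+1}$. Let $\psi_0$ be the identity and let $\psi_{j+1}=\psi_j\circ\varphi_j$. At each stage $j$ we perform one of the following countably many tasks, with each task (c) for $n$ scheduled after task (a) for $n$.

(a) \emph{Given $n$.} Add $v_n$ to $F_j$ to form $F_{j+1}$. Since $\psi_j^*\mu$ is faithful, we can choose $\varphi_j$ such that $\psi_{j+1}^*\mu$ represents $L_{v_n}$, say by $e_n$. All later $\varphi_i$ preserve $v_n$, so
\begin{equation}\label{keep}
\mu_{\psi_i(x)}(e_n)=1_{L_{v_n}}(x)\quad\text{for all $i>j$ and $x\in X$.}
\end{equation}
Choose a complete metric $d_n$ for a Polish topology on $X$ that refines $\tau$ and makes $y\mapsto\mu_y(e_n)$ continuous.

(b) \emph{Given a leaf $l$.} Let $\varphi_j$ be the identity. Form $F_{j+1}$ by adding $l$ and the finitely many leaves on which $\psi_j(x)(l)$ depends. Then $\psi_i(x)(l)=\psi_j(x)(l)$ for all $i\geq j$. Moreover, each such $\psi_i$ maps $L_l$ and its complement into the disjoint compact sets $\psi_j[L_l]$ and $\psi_j[X\setminus L_l]$, respectively.

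(c) \emph{Given $n$, $m$, and a basic set $U$.} Countably many Borel sets of $d_n$-diameter less than $2^{-m}$ cover $X$. For one of them, $S$, the set $\psi_j^{-1}[S]$ is comeager in a basic set $U'\subseteq U$. Form $F_{j+1}$ by adding the nodes that define $U'$. By Lemma~\ref{switch}, we can choose $\varphi_j$ with range disjoint from $U'\setminus\psi_j^{-1}[S]$. Then $\psi_i[U']\subseteq S$ for all $i>j$.

By (b), the maps $\psi_i$ converge uniformly to an embedding $\psi$. For fixed $n$ and $m$, the sets $U'$ from (c) have $\tau$-dense union. Let $C$ be the intersection of these unions. If $x\in C$, then $(\psi_i(x))_{i<\om}$ is $d_n$-Cauchy for every $n$, and its $d_n$-limit can only be $\psi(x)$. The labels and the function $y\mapsto\mu_y(e_n)$ are $d_n$-continuous, so the lemma follows from \eqref{keep} and the fact that every $\psi_i$ preserves $F$.
\end{proof}

The second step uses separation to detect that \emph{no} child is on. It is in the spirit of the Posner-Robinson theorem~\cite{pr} and Solecki's dichotomy~\cite{so}, both of which extract a full jump from much weaker information.

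\begin{lemma}\label{reach}
Every node is reachable.
\end{lemma}
\begin{proof}
Proceed by induction on rank. Given $v$, $\mu$, and $F$ as in Lemma~\ref{fusion}, take $\psi$, $(e_n)_{n<\om}$, and $C$ from that lemma. Set $\nu=\psi^*\mu$ and $c_n=e_n-\bigvee_{m<n}e_m$. For $y\in C$, we have $\nu_y(c_n)=1$ if $v$ is off at $y$ and $n_v(y)=n$, and $\nu_y(c_n)=0$ otherwise.

Let $\{t_n:n<\om\}$ be dense in $\Cs$. The $c_n$ are pairwise disjoint, so for each $i<\om$ there is $b_i\in A$ that is above $c_n$ when $t_n(i)=1$ and disjoint from $c_n$ when $t_n(i)=0$. For $s\in{}^m2$, set
\[
b^s=\bigwedge_{s(i)=1}b_i\wedge\bigwedge_{s(i)=0}-b_i.
\]
Then $c_n\leq b^{t_n\res m}$ for all $m$ and $n$. For $t\in\Cs$, define the Borel function $w_t(y)=\inf_m\nu_y(b^{t\res m})$. We have $\sum_t w_t(y)\leq1$ for every $y$. Hence, given an integer $r\geq1$ and a basic set $U$, there are at most $r$ points $t$ for which $\{y:w_t(y)\geq1/r\}$ is comeager in $U$. It follows that, for all but countably many $t$, the function $w_t$ vanishes on a comeager set. Fix such a $t$ and shrink $C$ so that $w_t$ vanishes on $C$.

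Choose an infinite $N\subseteq\om$ such that $(t_n)_{n\in N}$ converges to $t$. Apply Lemma~\ref{switch} to $F\cup\{v\}$, $C$, $v$, and $N$ to get an embedding $\theta$. After adding finitely many elements to $N$, we have $n_v(\theta(x))\in N$ whenever $v$ is off at $x$. For each $m$, set
\[
g_m=-\Bigl(b^{t\res m}\vee\bigvee\{c_n:n\in N\text{ and }t_n\res m\neq t\res m\}\Bigr),
\]
noting that the join is finite. Then $g_m\wedge c_n=0$ for all $m<\om$ and $n\in N$. Choose $e\in A$ above every $g_m$ and disjoint from every $c_n$ with $n\in N$.

Let $x\in X$ and $y=\theta(x)\in C$. If $v$ is on at $x$, then every $c_n$ is $\nu_y$-null, so
\[
\nu_y(e)\geq\sup_m\nu_y(g_m)=1-w_t(y)=1.
\]
If $v$ is off at $x$, then $\nu_y(c_n)=1$ for some $n\in N$, so $\nu_y(e)=0$. Thus, $(\psi\circ\theta)^*\mu$ represents $L_v$. Finally, $\psi\circ\theta$ preserves $F$ because $\theta$ preserves $F$ and maps into $C$.
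\end{proof}

\begin{theorem}\label{represent}
Let $\mu$ be a faithful Borel family over a Cantor space $K$, on an algebra with the countable separation property. For all Borel sets $S_0,\ldots,S_{k-1}\subseteq\Cs$, there is a continuous $\varphi\colon\Cs\rightarrow K$ such that $\varphi^*\mu$ represents every $S_j$.
\end{theorem}
\begin{proof}
Choose $\xi\geq1$ such that every $S_j$ is $\Pg{\xi}$, form $T$ and $X$ accordingly, and identify $K$ with $X$. Apply Lemma~\ref{reach} to the roots $r^0,\ldots,r^{k-1}$ in turn, each time preserving all of them. The composite is an embedding $\psi$ such that $\psi^*\mu$ represents every $L_{r^j}$. Set $\varphi=\psi\circ\chi$ where $\chi$ is as in Lemma~\ref{basic}.
\end{proof}

We can now answer Stone's question.

\begin{theorem}\label{stone}
Let $Y$ and $\mcI$ be as in Definition~\ref{dlift} and let $\rho$ be a Borel linear lifting for $\mcI$. For every Borel $S\subseteq\Cs$, there are a Borel $E\subseteq Y$ and a continuous $\varphi\colon\Cs\rightarrow Y$ such that $\rho(E)\circ\varphi=1_S$. Hence, the values of $\rho$ have Baire classes unbounded in $\om_1$. In particular, no lifting for measure or for category takes all its values in a single class $\Sg{\xi}$ with $\xi<\om_1$.
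\end{theorem}
\begin{proof}
Fix a countable base of $Y$. The points $y$ such that $\rho(U)(y)=1_U(y)$ for all $U$ in this base form a Borel set whose complement is in $\mcI$. This set is uncountable, so it contains a Cantor set $K$. Setting $\mu_y(E)=\rho(E)(y)$ defines a Borel family over $K$ on $\Bor(Y)$. It is faithful because each clopen subset of $K$ is the trace of a finite union of members of the base. Apply Theorem~\ref{represent}.
\end{proof}

\begin{remark}
Additivity is essential. The Lebesgue density operator chooses representatives for measure, preserves finite intersections, and has all its values in $\Pg{3}$.
\end{remark}

Theorem~\ref{represent} also has consequences that mention no ideal.

\begin{corollary}
Let $1\leq\xi<\om_1$.
\begin{enumerate}
\item No field of sets between $\Clop(\Cs)$ and $\Sg{\xi}$ has the countable separation property.
\item If $\pi$ is a continuous map from a zero-dimensional compact $F$-space onto $\Cs$, then $\pi$ has no right inverse $s$ under which every clopen set has a $\Sg{\xi}$ preimage.
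\end{enumerate}
\end{corollary}
\begin{proof}
For (1), let $\mu_x$ be the point mass at $x$. For (2), let it be the point mass at $s(x)$ on the clopen algebra, which has the countable separation property.
\end{proof}

\section{Consequences of forcing axioms}\label{axioms}

Each value of a Borel lifting has some countable rank. To refute the existence of a lifting, we therefore try to combine $\al_1$ witnesses to Theorem~\ref{represent}, of unbounded ranks, into finitely many sets. As in~\cite{sh} and~\cite{bs}, we make room for the witnesses by using annuli around different points.

Throughout this section, $\mcI$ is as in Definition~\ref{dlift} and $\Bor(Y)/\mcI$ is ccc. This includes measure and category. Suppose that $\rho$ is a Borel linear lifting for $\mcI$. Applying a Borel isomorphism, we may assume that $Y=\Cs$. Choose a Cantor set $K\subseteq Y$ on which $\rho(U)=1_U$ for all clopen $U$, choose a continuous retraction $r\colon Y\rightarrow K$, and identify $K$ with $\Cs\times\Cs$. For $p\in K$ and Borel $S\subseteq K$, set
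\[
m_p(S)=\rho(r^{-1}[S])(p).
\]
Then $m_p$ is a finitely additive probability measure that agrees on clopen sets with the point mass at $p$, and $p\mapsto m_p(S)$ is Borel. Call $a\in\Cs$ \emph{exceptional} if $r^{-1}[\{a\}\times\Cs]\notin\mcI$. By the ccc, only countably many $a$ are exceptional. For all other $a$, the set $\{a\}\times\Cs$ is null for every $m_p$.

\begin{definition}
For distinct $a,a'\in\Cs$, let $\Delta(a,a')$ be the first coordinate at which they differ. For $l<\om$ and $s\in{}^l2$, define the \emph{cell}
\[
c(a,s)=\{(a',t)\in K: a'\neq a,\ \Delta(a,a')=l,\text{ and }t\res l=s\};
\]
we call $l$ its \emph{level}. For $D\subseteq\om$, let $\mcC(a,D)$ be the set of cells $c(a,s)$ with level in $D$, and let $R(a,D)=\bigcup\mcC(a,D)$.
\end{definition}

The members of $\mcC(a,\om)$ are clopen and partition the complement of $\{a\}\times\Cs$. Among the three values of $\Delta$ on three distinct points, the two smallest are equal. Therefore:
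\begin{itemize}
\item[($*$)] If $a\neq a'$, the cells $c(a,s)$ and $c(a',s')$ intersect, and neither has level $\Delta(a,a')$, then $s=s'$, the cells are equal, and their level is less than $\Delta(a,a')$.
\end{itemize}

\begin{lemma}\label{local}
Suppose that $\delta>0$ and $m_{(a,t)}(R(a,D))\geq\delta$ for uncountably many $t$. For every $k<\om$ and Borel $b\colon\Cs\rightarrow k$, there are a map $h\colon\mcC(a,D)\rightarrow k$ and a continuous $\varphi\colon\Cs\rightarrow\{a\}\times\Cs$ such that
\[
m_{\varphi(x)}\Bigl(\bigcup h^{-1}\{b(x)\}\Bigr)\geq\delta\quad\text{for all }x\in\Cs.
\]
\end{lemma}
\begin{proof}
The points $t$ in the hypothesis form a Borel set, so there is a Cantor set $Q$ of them. For $t\in Q$ and $E\subseteq\mcC(a,D)$, set
\[
\mu_t(E)=m_{(a,t)}\bigl(\textstyle\bigcup E\bigr)\big/m_{(a,t)}(R(a,D)).
\]
This is a Borel family over $Q$ on the power set of $\mcC(a,D)$. Each single cell is null because it is clopen and misses $(a,t)$. If $W\subseteq\Cs$ is clopen, then all but finitely many cells in $\mcC(a,D)$ are contained in or disjoint from $\Cs\times W$. Hence, the set of cells contained in $\Cs\times W$ represents $W\cap Q$, and $\mu$ is faithful.

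By Theorem~\ref{represent}, there are a continuous $\psi\colon\Cs\rightarrow Q$ and sets $E_j$ representing $b^{-1}\{j\}$ in $\psi^*\mu$. Let $\varphi(x)=(a,\psi(x))$, and let $h(c)$ be the least $j$ with $c\in E_j$, or $0$ if there is none.
\end{proof}

A poset is \emph{$\sigma$-$n$-linked} if it is a countable union of sets in which every $n$ elements have a common lower bound in the poset. For $n\geq2$, such posets are ccc. The poset in the next proof is a variant of the one that Avil\'es and Todorcevic~\cite{at} used to separate multiple gaps.

\begin{theorem}\label{ma}
Suppose that $2\leq n<\om$ and $\mathrm{MA}_{\al_1}$ holds for $\sigma$-$n$-linked posets. If $\Bor(Y)/\mcI$ is ccc, then there is no Borel linear lifting for $\mcI$.
\end{theorem}
\begin{proof}
Suppose that there is one, and use the above notation. Let $D_0$ and $D_1$ be the sets of even and odd numbers. For each nonexceptional $a$, choose $i(a)<2$ such that $m_{(a,t)}(R(a,D_{i(a)}))\geq1/2$ for uncountably many $t$. For exceptional $a$, set $i(a)=0$.

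Our hypothesis implies $\cont>\al_1$, so Sierpi\'nski's argument gives $i<2$ and uncountably many $a$ with $i(a)=i$ and with the same restriction to $D_i$. Indeed, suppose that this fails for $i=0$, and fix a set $P$ of $\al_1$ maps from $D_0$ to $2$. Each $p\in P$ has only countably many $q\colon D_1\rightarrow2$ with $i(p\cup q)=0$. Hence, some $q$ satisfies $i(p\cup q)=1$ for all $p\in P$.

Set $D=D_i$, and choose distinct nonexceptional points $a_\xi$, for $1\leq\xi<\om_1$, from the set just found. Let $\mcC_\xi=\mcC(a_\xi,D)$ and $\mcC=\bigcup_\xi\mcC_\xi$. Since $\Delta(a_\xi,a_\eta)\notin D$ for $\xi\neq\eta$, statement ($*$) shows that $\mcC$ is a countable family of pairwise disjoint clopen sets and that the $\mcC_\xi$ have pairwise finite intersections.

Set $k=2n+1$. For each $\xi$, there is a Borel $b_\xi\colon\Cs\rightarrow k$ with the following property.
\begin{equation}\label{diag}
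\text{If $\Sg{\xi}$ sets $O_0,\ldots,O_{k-1}$ cover $\Cs$, then $x\in O_{b_\xi(x)}$ for some $x$.}
\end{equation}
To see this, take $\Sg{\xi}$ subsets $U_0,\ldots,U_{k-1}$ of $\Cs\times\Cs$ whose tuples of vertical sections include all $k$-tuples of $\Sg{\xi}$ sets. Let $b_\xi(x)$ be the least $j$ with $(x,x)\in U_j$, or $0$ if there is none. Any $x$ that codes the given cover is as required. Apply Lemma~\ref{local} to $a_\xi$, $D$, $1/2$, and $b_\xi$ to obtain $h_\xi\colon\mcC_\xi\rightarrow k$ and $\varphi_\xi$.

Next, we find $g\colon\mcC\rightarrow[k]^{\leq n}$ such that, for every $\xi$, we have $h_\xi(c)\in g(c)$ for all but finitely many $c\in\mcC_\xi$. A condition is a pair $(s,F)$ where $s$ is a finite partial map from $\mcC$ to $[k]^{\leq n}$, $F$ is a finite set of indices, and the sets $\mcC_\xi\setminus\dom s$ for $\xi\in F$ are pairwise disjoint. Declare $(s',F')\leq(s,F)$ if $s'\supseteq s$, $F'\supseteq F$, and $h_\xi(c)\in s'(c)$ whenever $\xi\in F$ and $c\in\mcC_\xi\cap\dom s'\setminus\dom s$.

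A condition demands at most one color at each cell outside its domain. Hence, given $n$ conditions $(s,F_j)$ with the same $s$, we can meet all their demands on any finite set of new cells. Taking enough cells to include the pairwise intersections of the $\mcC_\xi$ for $\xi\in\bigcup_jF_j$, we get a common extension. Thus, the poset is $\sigma$-$n$-linked. The same argument shows that any given cell can be added to $\dom s$ and any given index to $F$. A filter meeting these $\al_1$ dense sets yields $g$.

For $j<k$, let $S_j=\bigcup\{c\in\mcC:j\in g(c)\}$ and $O_j=\{p\in K:m_p(S_j)<1/2\}$. No point is in more than $n$ of the open sets $S_j$, so $\sum_{j<k}m_p(S_j)\leq n<k/2$. Therefore, the Borel sets $O_j$ cover $K$. Choose $\xi$ such that all of them are $\Sg{\xi}$. For every $x$, the set $S_{b_\xi(x)}$ contains all but finitely many of the cells in $h_\xi^{-1}\{b_\xi(x)\}$, and each of these cells is $m_{\varphi_\xi(x)}$-null. Hence, $\varphi_\xi(x)\notin O_{b_\xi(x)}$ for every $x$. The sets $\varphi_\xi^{-1}[O_j]$ now contradict \eqref{diag}.
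\end{proof}

\begin{corollary}
Assume Martin's Axiom. For measure, and likewise for category, the following are equivalent.
\begin{enumerate}
\item There is a Borel lifting.
\item There is a Borel linear lifting.
\item $\mathcal{P}(\om)$ has the WFN.
\item CH holds.
\end{enumerate}
In particular, the Proper Forcing Axiom implies that there are no such liftings.
\end{corollary}
\begin{proof}
We have $(4)\Rightarrow(1)$ by~\cite{vns}, $(1)\Rightarrow(2)$ trivially, and $(2)\Rightarrow(4)$ by Theorem~\ref{ma}. Since $\mathfrak{b}=\cont$, the equivalence of (3) and (4) is in~\cite{fks}.
\end{proof}

Todorcevic's Open Coloring Axiom~\cite{to}, or OCA, says that every open graph on a separable metrizable space either has an uncountable clique or is covered by countably many independent sets.

\begin{theorem}\label{oca}
Assume OCA. If $\Bor(Y)/\mcI$ is ccc, then there is no Borel linear lifting for $\mcI$.
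\end{theorem}
\begin{proof}
Again suppose that there is one. A \emph{pattern} is a sequence $h$ such that each $h(l)$ is either the symbol $\star$ or a map from ${}^l2$ to $2$. For $j<2$, let $S_j(a,h)$ be the union of the cells $c(a,s)$ with $h(|s|)\neq\star$ and $h(|s|)(s)=j$. Let $\mcX$ be the set of triples $(a,h,\xi)$, with $1\leq\xi<\om_1$, such that $\{p:m_p(S)>1/2\}$ is not $\Sg{\xi}$ for any Borel $S$ that contains $S_1(a,h)$ and misses $S_0(a,h)$.

Give the patterns the product topology and identify $\om_1$ with a set of reals. Join $(a,h,\xi)$ to $(a',h',\xi')$ if $a\neq a'$, $\xi\neq\xi'$, and, for $l=\Delta(a,a')$,
\[
h\res l=h'\res l\quad\text{and}\quad h(l)=h'(l)=\star.
\]
This is an open graph on $\mcX$. Given a clique, let $S$ be the union of its sets $S_1(a,h)$. Then $S$ is open and, by ($*$), misses all the clique's sets $S_0(a,h)$. Since $\{p:m_p(S)>1/2\}$ is Borel, the ordinals in the clique are bounded, so the clique is countable. By OCA, $\mcX$ is a union of independent sets $\mcX_n$, $n<\om$.

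For each $n$ and each pair of finite sequences that are initial segments of $a$ and $h$ for some $(a,h,\xi)\in\mcX_n$, select one such triple. Fix $\xi\geq1$ that occurs in none of the countably many selected triples. Given $n$, $s\in{}^l2$, and an initial segment $\eta$ of a pattern, also of length $l$, there is a bit $\pi_n(s,\eta)$ such that
\begin{equation}\label{predict}
\text{no $(a,h,\xi)\in\mcX_n$ has both $s^\frown\pi_n(s,\eta)\subseteq a$ and $\eta^\frown{\star}\subseteq h$.}
\end{equation}
Otherwise, a triple witnessing the failure of one bit would be joined to the selected triple for the other bit.

We now construct $a\in\Cs$ along with consecutive finite intervals $I_0,I_1,\ldots$ partitioning $\om$. Suppose that $I_{3n+i}$, where $i<3$, is to begin at $l$. List the initial segments of patterns of length $l$ as $\eta_0,\ldots,\eta_{q-1}$. For $j<q$, recursively set $a(l+j)=\pi_n(a\res(l+j),\eta_j')$, where $\eta_j'$ is $\eta_j$ followed by $j$ copies of $\star$. Use one more coordinate to make $a$ differ from the $n$th exceptional point, if there is one, and end the interval there. By \eqref{predict}, if $h$ is constantly $\star$ on $I_{3n+i}$, then $(a,h,\xi)\notin\mcX_n$.

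For $i<3$, let $D_i=\om\setminus\bigcup_nI_{3n+i}$. Since $a$ is not exceptional, the three numbers $m_{(a,t)}(R(a,D_i))$ sum to $2$ for every $t$. Hence, for some $i$, the hypothesis of Lemma~\ref{local} holds for $D_i$ with $\delta=2/3$. Apply that lemma to the indicator of a Borel set $B\notin\Sg{\xi}$, and regard the resulting coloring as a pattern $h$ that is $\star$ exactly off $D_i$. If a Borel set $S$ contains $S_1(a,h)$ and misses $S_0(a,h)$, then $m_{\varphi(x)}(S)$ is at least $2/3$ on $B$ and at most $1/3$ off $B$. Thus, $(a,h,\xi)$ is in $\mcX$ but in no $\mcX_n$, a contradiction.
\end{proof}

\section{Liftings without the WFN}\label{without}

The hypotheses of Theorems~\ref{ma} and~\ref{oca} both imply $\mathfrak{b}>\al_1$, and so both refute the WFN of $\mathcal{P}(\om)$. One might suspect that this is why they refute Borel liftings. We show that it is not.

Let $M$ be the measure algebra of $\Cs$, with measure $\lambda$. A \emph{lifting of} a subalgebra $B$ of $M$ is a homomorphism from $B$ to $\Bor(\Cs)$ that chooses a member of each class. If $B\leq_{\al_0}B'$, as in the classical Freese-Nation property, then sending $e\in B'$ to the least element of $B$ above $e$ preserves joins and fixes $B$. We ask only for countably many approximations to such a map.

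\begin{definition}
Let $B\subseteq B'$ be subalgebras of $M$. Given a finite subalgebra $E$ of $B'$ and $\varepsilon>0$, a map $u\colon B'\rightarrow B$ is an \emph{$(E,\varepsilon)$-projection} if
\begin{enumerate}
\item $u(e\vee e')=u(e)\vee u(e')$ for all $e,e'\in E$,
\item $u(e)=e$ for all $e\in E\cap B$, and
\item\label{close} $\lambda(e-u(e))<\varepsilon$ for all $e\in E$.
\end{enumerate}
Write $B\ap B'$ if some countable set of maps contains an $(E,\varepsilon)$-projection for every $E$ and $\varepsilon$.
\end{definition}

\begin{lemma}\label{extend}
If $\mathfrak{p}>\al_1$, $|B'|\leq\al_1$, and $B\ap B'$, then every lifting $\rho$ of $B$ extends to a lifting of $B'$.
\end{lemma}
\begin{proof}
List the countably many maps, each infinitely often. For finite $E$ and rational $\varepsilon$, the sets of indices of $(E,\varepsilon)$-projections form a filter base of at most $\al_1$ infinite sets. Passing to a pseudointersection, we get a sequence $(u_n)_{n<\om}$ such that, for each $E$ and $\varepsilon$, all but finitely many $u_n$ are $(E,\varepsilon)$-projections. Set
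\[
\theta(e)=\bigcap_{m<\om}\bigcup_{n\geq m}\rho(u_n(e)).
\]
Then $\theta\colon B'\rightarrow\Bor(\Cs)$ preserves finite joins and extends $\rho$. By Fatou's lemma, $\theta(e)$ contains almost all of $e$.

The rest is the recursion of von Neumann and Stone~\cite{vns}. We construct a lifting $\rho'$ with $\rho'(e)\subseteq\theta(e)$ along a continuous chain of countable subalgebras, starting from $\{0,1\}$. Suppose that $\rho'$ is defined on $E$, and let $e\in B'$. Define Borel sets
\[
P=\bigcup_{f\in E}\bigl(\rho'(f)\setminus\theta(f-e)\bigr)\quad\text{and}\quad
Q=\bigcup_{f\in E}\bigl(\rho'(f)\setminus\theta(f\wedge e)\bigr).
\]
They are disjoint because $\rho'(f)\cap\rho'(f')\subseteq\theta(f\wedge f')\subseteq\theta(f-e)\cup\theta(f'\wedge e)$. Modulo null sets, $P$ is below $e$ and $Q$ is disjoint from $e$. Hence, $e$ has a Borel representative $S$ that contains $P$ and misses $Q$. For all $f\in E$,
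\[
\rho'(f)\cap S\subseteq\theta(f\wedge e)\quad\text{and}\quad\rho'(f)\setminus S\subseteq\theta(f-e).
\]
Since $\theta(0)=\varnothing$, setting $\rho'(e)=S$ extends $\rho'$ to a lifting of the algebra generated by $E\cup\{e\}$, and this extension is still below $\theta$.

At the end, for $b\in B$ we have $\rho'(b)\subseteq\rho(b)$ and $\rho'(-b)\subseteq\rho(-b)$. Thus, $\rho'$ extends $\rho$.
\end{proof}

Using Borel codes, we regard the measure algebra $M^V$ of a ground model as a subalgebra of the measure algebra of any forcing extension.

\begin{lemma}\label{forcing}
If $V[G]$ is a $\sigma$-centered forcing extension of $V$, then $M^V\ap M^{V[G]}$.
\end{lemma}
\begin{proof}
In $V$, write the positive part of the completion of the forcing as a union of proper filters $Q_n$, $n<\om$. Choose a name $\dot e$ for each $e\in M^{V[G]}$, using the canonical name if $e\in M^V$. The filter
\[
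\Phi_n(e)=\{a\in M^V:\|\dot e\leq a\|\in Q_n\}
\]
belongs to $V$. Let $u_n(e)$ be its infimum, computed in $V$. Clearly, $u_n$ fixes $M^V$.

Given $E$ and a rational $\varepsilon>0$, choose for each $e\in E$ a clopen set $c_e$ with $\lambda(e\mathbin{\triangle}c_e)<\varepsilon/2$. Some condition in $G$ forces these inequalities and all the true join equations between members of $E$. Let $Q_n$ contain this condition. For $e,e'\in E$,
\[
\Phi_n(e\vee e')=\Phi_n(e)\cap\Phi_n(e')=\{a\vee a':a\in\Phi_n(e),\ a'\in\Phi_n(e')\},
\]
so $u_n(e\vee e')=u_n(e)\vee u_n(e')$. Moreover, $\lambda(c_e-a)<\varepsilon/2$ for all $a\in\Phi_n(e)$. Since $\Phi_n(e)$ is downward directed, $\lambda(c_e-u_n(e))\leq\varepsilon/2$. Hence, $u_n$ is an $(E,\varepsilon)$-projection.
\end{proof}

\begin{theorem}\label{centered}
It is consistent with ZFC that $\cont=\al_2$, Martin's Axiom holds for $\sigma$-centered posets, and there are Borel liftings for measure and for category. In such a model, $\mathcal{P}(\om)$ lacks the WFN.
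\end{theorem}
\begin{proof}
Over a model of GCH, perform the usual finite support iteration of length $\om_2$ of $\sigma$-centered posets of size at most $\al_1$ that forces Martin's Axiom for $\sigma$-centered posets. Then $\mathfrak{p}=\cont=\al_2$. The intermediate models $V_\alpha$, $\alpha<\om_2$, satisfy CH. A finite support iteration of $\sigma$-centered posets of length less than $\cont^+$ is $\sigma$-centered (see~\cite{ta}), so $V_\beta$ is a $\sigma$-centered extension of $V_\alpha$ whenever $\alpha<\beta<\om_2$.

Work in the final model. Set $B_\alpha=M^{V_\alpha}$ and $B_{<\beta}=\{0,1\}\cup\bigcup_{\alpha<\beta}B_\alpha$. Each $B_\alpha$ has size $\al_1$, and $M=B_{<\om_2}$. By Lemma~\ref{extend}, it suffices to show that $B_{<\beta}\ap B_\beta$ for all $\beta<\om_2$, for then we can build an increasing chain of liftings.

If $\beta=0$, use the map that fixes $0$ and sends everything else to $1$. If $\beta$ is a successor, use Lemma~\ref{forcing}. If $\beta$ is a limit of countable cofinality, take the union of the families given by Lemma~\ref{forcing} for $B_\alpha\ap B_\beta$, as $\alpha$ ranges over a countable cofinal subset of $\beta$. This works because, for each finite $E$, the set $E\cap B_{<\beta}$ is contained in one such $B_\alpha$. If $\beta$ has uncountable cofinality, then $B_{<\beta}=B_\beta$.

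For category, repeat the argument without clause~\eqref{close}. That clause was used only to show that $\theta(e)$ contains almost all of $e$. This is trivial at stage $0$. At later stages, it holds because $\theta$ is monotone and extends a lifting of the clopen sets, and $e$ is the join of the countably many clopen sets below it.

Finally, $\mathfrak{b}=\al_2$, so $\mathcal{P}(\om)$ lacks the WFN by~\cite{fks}.
\end{proof}

\begin{question}
Between Theorems~\ref{ma} and~\ref{centered} lie the posets that are $\sigma$-$n$-linked for every $n$ at once, such as random and amoeba forcing. The proof of Theorem~\ref{ma} does not reach them because it fixes $n$ before choosing the number of colors. Is a Borel lifting for measure consistent with $\mathrm{MA}_{\al_1}$ for these posets? Is it consistent with the additivity of the null ideal being $\al_2$?
\end{question}

\end{document}
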